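# Quasi-particles and the linearized quantum Boltzmann equation for the weakly interacting Fermi gas

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study spin 1/2 fermions in $\mathbb R^3$ at positive temperature, with a short-range interaction of strength $\lambda$ and a fixed ultraviolet cut-off. The thermodynamic limit is taken first. As $\lambda\to0$, we determine the equilibrium time correlations up to any multiple of the kinetic time $\lambda^{-2}$. The one-particle Green function is that of a Landau quasi-particle: its decay rate is given by the golden rule, and its second-order energy is the derivative of the Huang–Yang functional. The fluctuations of the phase-space density follow the linearized Uehling–Uhlenbeck equation. The proof compares the dynamics with an explicit decay cascade on a Fock space of Wick polynomials. The remainder is controlled by a smoothing estimate for the interacting evolution.

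## 1. Introduction and main result

The static properties of dilute Fermi gases have recently been established to second order in the interaction. Giacomelli, Hainzl, Nam and Seiringer [GHNS1, GHNS2] proved the formula of Huang and Yang [HY] for the ground state energy. Related results concern low temperatures [CWZ], two dimensions [HSS], the momentum distribution [BGLL] and high density [BLPS].

The Huang–Yang correction is an integral over virtual collisions of two particles in the presence of the Fermi sea. According to Landau [La] and Galitskii [Ga], the same collisions govern the dynamics. The gas should consist of quasi-particles whose energy is the derivative of the total energy with respect to the occupation numbers. Their lifetime should be given by the golden rule, and their distribution should obey the quantum Boltzmann equation of Uehling and Uhlenbeck [UU]. We derive this picture from the many-body dynamics, at weak coupling and in thermal equilibrium.

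We abbreviate $(p_i,\sigma_i)\in\mathbb R^3\times\{\uparrow,\downarrow\}$ by $i$, and write
$$\int di=\sum_{\sigma_i}\int\frac{dp_i}{(2\pi)^3},\qquad \delta_P=(2\pi)^3\delta(p_1+p_2-p_3-p_4).$$
Let $a_i^*,a_i$ be the fermionic creation and annihilation operators, with $a^*(f)=\int d1\,f(1)a_1^*$. The Hamiltonian is
$$H=H_0+\lambda\mathcal V,\qquad H_0=\int d1\,(p_1^2-\mu)a_1^*a_1,$$
$$\mathcal V=\frac12\sum_{\sigma,\sigma'}\int dx\,dy\,V(x-y)\,c^*_{x,\sigma}c^*_{y,\sigma'}c_{y,\sigma'}c_{x,\sigma},\qquad c_{x,\sigma}=\int\frac{dp}{(2\pi)^3}\,\chi(p)e^{ip\cdot x}a_{p,\sigma}.\tag{1.1}$$

**Assumption 1.1.** The potential $V\in L^1(\mathbb R^3)$ is real, radial and compactly supported. The cut-off $\chi\in C_c^\infty(\mathbb R^3)$ is real and radial. The parameters $\beta>0$ and $\mu\in\mathbb R$ are arbitrary and fixed.

There is no sign condition on $V$, and $\chi$ may equal one on an arbitrarily large ball. In momentum space,
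$$\mathcal V=\frac14\int d1\,d2\,d3\,d4\ \delta_P\,v(12;34)\,a_1^*a_2^*a_4a_3,$$
$$v(12;34)=\Big(\hat V(p_1-p_3)\delta_{\sigma_1\sigma_3}\delta_{\sigma_2\sigma_4}-\hat V(p_1-p_4)\delta_{\sigma_1\sigma_4}\delta_{\sigma_2\sigma_3}\Big)\prod_{i=1}^4\chi(p_i).$$

Let $\alpha_t$ be the Heisenberg dynamics of $H$, and $\omega$ its Gibbs state at inverse temperature $\beta$. Both are defined in infinite volume (Proposition 2.1). Let $n_\lambda$ be the momentum distribution of $\omega$, and set
$$n(p)=\big(1+e^{\beta(p^2-\mu)}\big)^{-1},\qquad \bar n=1-n,\qquad \Omega=p_3^2+p_4^2-p_1^2-p_2^2 .$$
The Hartree–Fock energy and the second-order self-energy are
$$e(p_1)=p_1^2-\mu+\lambda\int d2\,v(12;12)\,n_\lambda(p_2),\tag{1.2}$$
$$\Sigma(p_1)=\frac12\int_0^\infty du\int d2\,d3\,d4\ \delta_P\,|v(12;34)|^2\,\big(n_2\bar n_3\bar n_4+\bar n_2n_3n_4\big)\,e^{iu\Omega}.\tag{1.3}$$
We put $E=e-\lambda^2\operatorname{Im}\Sigma$ and $\gamma=\operatorname{Re}\Sigma\ge0$. The Green function $G_t$ is defined by
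$$\omega\big(\{a(g),\alpha_t(a^*(f))\}\big)=\int d1\ \overline{g(1)}\,G_t(p_1)\,f(1).$$

**Theorem 1.2 (Quasi-particles).** *Let Assumption 1.1 hold. For all $\tau,M>0$ and every ball $K\subset\mathbb R^3$ there is a constant $C_M$ such that, for small $\lambda>0$,*
$$\sup_{0\le t\le\tau\lambda^{-2}}\ \big\|G_t-e^{itE-\lambda^2t\gamma}\big\|_{L^\infty(K)}\le C_M|\log\lambda|^{-M}.$$

The Uehling–Uhlenbeck equation for a distribution $F(x,p,\sigma)$, with $\bar F=1-F$, reads
$$\partial_sF_1+2p_1\cdot\nabla_xF_1=\pi\int d2\,d3\,d4\ \delta_P\,\delta(\Omega)\,|v|^2\big(\bar F_1\bar F_2F_3F_4-F_1F_2\bar F_3\bar F_4\big).$$
Setting $F=n+n\bar ng$ and linearizing gives $\partial_sg+2p\cdot\nabla_xg=-\mathcal Lg$, where
$$(\mathcal Lg)(1)=\frac{\pi}{n_1\bar n_1}\int d2\,d3\,d4\ \delta_P\,\delta(\Omega)\,|v|^2\,n_1n_2\bar n_3\bar n_4\,(g_1+g_2-g_3-g_4).\tag{1.4}$$
This operator is bounded and nonnegative for the inner product $\langle g,f\rangle_{\rm eq}=\int dx\int d1\ n_1\bar n_1\,\bar gf$.

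Let $f(x,p,\sigma)$ be a function whose Fourier transform $\hat f(k,p,\sigma)$ in $x$ belongs to $C_c^\infty$. The fluctuation of the Wigner function on the scale of the mean free path is
$$\zeta(f)=\lambda^{3}\big(X_f-\omega(X_f)\big),\qquad X_f=\sum_\sigma\int\frac{dk\,dp}{(2\pi)^6}\,\hat f(k,p,\sigma)\,a^*_{p+\lambda^2k/2,\sigma}\,a_{p-\lambda^2k/2,\sigma}.$$
Thus $X_f$ is the second quantization of the operator with Weyl symbol $f(\lambda^2x,p,\sigma)$.

**Theorem 1.3 (Linearized quantum Boltzmann equation).** *Let Assumption 1.1 hold, and let $f,g$ be as above. For all $\tau,M>0$ there is a constant $C_M$ such that, for small $\lambda>0$,*
$$\sup_{0\le s\le\tau}\Big|\omega\big(\zeta(g)^*\,\alpha_{s/\lambda^2}(\zeta(f))\big)-\big\langle g,e^{s(2p\cdot\nabla_x-\mathcal L)}f\big\rangle_{\rm eq}\Big|\le C_M|\log\lambda|^{-M}.$$

To see the connection with the Huang–Yang formula, consider
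$$\mathcal E[n]=-\frac{\lambda^2}4\,\mathrm{P.V.}\!\int d1\,d2\,d3\,d4\ \delta_P\,|v|^2\,\frac{n_1n_2\bar n_3\bar n_4}{\Omega}.$$
At zero temperature, with $\lambda\hat V$ replaced by $8\pi a$ and $\chi$ by $1$, this is the Pauli-blocked term of the Huang–Yang integral in [GHNS1]. Differentiation gives $\delta\mathcal E/\delta n=-\lambda^2\operatorname{Im}\Sigma$. Theorem 1.2 therefore confirms Landau's rule for the quasi-particle energy at second order.

Earlier derivations of the quantum Boltzmann equation for an interacting Fermi gas proceed term by term in perturbation theory [Hu, HL, BCEP], assume approximate quasi-freeness of the evolved state [ESY], or concern times on which collisions are a small correction [CC]. The kinetic limit of equilibrium time correlations was formulated, for lattice fermions, by Lukkarinen and Spohn [LS1].

The closest rigorous results known to us are classical. In [LS2] the analogue of Theorem 1.2 is proved for the lattice nonlinear Schrödinger equation, for short kinetic times. The wave kinetic equation is derived in [DH]. For hard spheres, the analogue of Theorem 1.3 is proved in [BLLS] for short times and in [BGSS] for all times. We are not aware of an earlier proof that covers all kinetic times for an interacting Fermi gas at positive density.

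Our theorems do not cover the nonlinear equation, zero temperature, the removal of $\chi$, or the dilute limit at fixed potential.

The proof borrows several ideas. Invariance of the equilibrium state is used to bound remainders, as in [LS2, BGSS]. Damped propagators and the subdivision of time come from Erdős and Yau [EY]. Wick polynomials built from exact cumulants appear in [LM], and the grading of a generator by degree in [LQSY]. Section 5 uses Kato smoothness [Ka] in the manner of [IO]. The new point is that all estimates can be made in operator norm on a Fock space with at most $C|\log\lambda|$ particles. No graph expansion of the dynamics is needed.

**Organization of the paper.** Section 2 introduces the Fock space and the trial vector, and states the two key estimates, Propositions 2.5 and 2.6. Section 3 contains dispersive bounds. The key estimates are proved in Sections 4 and 5, and combined in Section 6. The appendices treat the Gibbs state and the evaluation of the collision terms.

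## 2. Main ingredients in the proof

Throughout, $\lambda$ is small, $\tau\ge1$, and
$$\ell=|\log\lambda|,\qquad T=\tau\lambda^{-2}.$$
We fix $\tilde\chi\in C_c^\infty$ equal to one on $\operatorname{supp}\chi$. We enlarge the ball $K$ so that it contains the support of $\tilde\chi$ and all momenta occurring in the test functions. Constants $C$, including those in exponents, may depend on the fixed data but not on $M$.

### 2.1 The Gibbs state

For $z=(p,\sigma,\varsigma)$ with $\varsigma=\pm$, let $\phi_{p,\sigma,+}=a^*_{p,\sigma}$ and $\phi_{p,\sigma,-}=a_{-p,\sigma}$. The cumulant (truncated expectation) of $m$ such fields is the delta function of the total momentum times a kernel $\kappa_m$.

**Proposition 2.1 (Cumulant bounds).** *For small $\lambda$, the dynamics $\alpha_t$ and the state $\omega$ exist in infinite volume. The state is invariant under $\alpha_t$, translations, rotations, spin rotations and gauge transformations. The functions $n_\lambda-n$ and $\kappa_m$, $m\ge4$, vanish unless all momenta lie in $\operatorname{supp}\chi$. Moreover,*
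$$\|n_\lambda-n\|_{C^{20}}\le C\lambda,\qquad \|\kappa_m\|_{C^{20}}\le m!\,C^m\lambda^{m/2-1}\quad(m\ge4).\tag{2.1}$$

This is a standard consequence of the fermionic tree expansion; see Appendix A. Odd cumulants vanish. By (1.2), $e$ is radial and differs from $p^2-\mu$ by $O(\lambda)$ in every $C^k$ norm.

Let $\mathcal H$ be the Hilbert space obtained from the observables with inner product $\omega(X^*Y)$. Since $\omega$ is invariant, $\alpha_t$ acts on $\mathcal H$ as a unitary group $e^{it\mathbf L}$, with $\mathbf LX=[H,X]$.

### 2.2 Wick polynomials

Wick monomials are defined by the generating function
$$:\!e^{\phi(\theta)}\!:\ =e^{\phi(\theta)-\Phi(\theta)},\qquad \Phi(\theta)=\log\omega\big(e^{\phi(\theta)}\big),$$
where the test function $\theta$ has odd Grassmann coefficients. They are antisymmetric, and they involve all cumulants of the interacting state.

Let $\mathfrak k$ be the $L^2$ space in the variable $z$. Let $\mathcal F=\bigoplus_N\mathcal F_N$ be the antisymmetric Fock space over $\mathfrak k$. We call its particles *legs*. We only use vectors whose momenta all lie in $K$. With $w(p,\sigma,+)=\bar n(p)$ and $w(p,\sigma,-)=n(p)$, define for $\xi\in\mathcal F_N$
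$$I\xi=\frac1{\sqrt{N!}}\int\xi(z_1,\dots,z_N)\prod_{i=1}^Nw(z_i)^{-1/2}\ :\!\phi_{z_1}\cdots\phi_{z_N}\!:\ \in\mathcal H.$$
At $\lambda=0$ this map is isometric. We write $x_i=i\nabla_{p_i}$ for the position of leg $i$, and measure the closeness of two legs by
$$W_{ik}=\big(1+|x_i-x_k|^2\big)^{-1}.$$

**Definition 2.2 (Vertices).** For $m,j\ge1$, an $m\to j$ *vertex* is an operator $Y:\mathfrak k^{\otimes m}\to\mathfrak k^{\otimes j}$ whose kernel is a momentum-conserving delta function times a function $y\in C^{20}$. We require $y$ to vanish unless all momenta lie in $\operatorname{supp}\chi$. The second quantization of $Y$ is denoted by the same letter. On $\mathcal F_N$ it is $Y\otimes1$, followed by antisymmetrization and multiplication by a number at most $(N+j)^{(m+j)/2}$. Legs on which $Y$ does not act are *spectators*.

At fixed total momentum, $Y$ has a bounded kernel on a bounded set. Also, $W_{ik}^{-1}$ is a second-order differential operator that preserves the total momentum. Hence, for any two inputs $i\ne k$,
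$$\|Y\|\le C^{m+j}\|y\|_\infty,\qquad \|Y\xi\|\le C^{m+j}\|y\|_{C^2}\|W_{ik}\xi\|.\tag{2.2}$$

**Proposition 2.3 (The Liouvillian on Fock space).** *On $\mathcal F_{\le10\ell}$ we have*
$$|\langle I\xi,I\xi'\rangle-\langle\xi,\xi'\rangle|\le\lambda\ell^C\|\xi\|\|\xi'\|.\tag{2.3}$$
*On $\mathcal F_{\le10\ell-2}$ we have $\mathbf LI=I\mathbb L$, where*
$$\mathbb L=L_0+\lambda(B_++B_-+D)+R,\qquad L_0=d\Gamma(\varsigma e(p)).\tag{2.4}$$
*Here $B_+,B_-,D$ are $1\to3$, $3\to1$ and $2\to2$ vertices, whose kernels differ from their values at $\lambda=0$ by $O(\lambda)$ in $C^{20}$. For two inputs of opposite sign, the kernel of $D$ contains the factor $n_\lambda(p_1)-n_\lambda(p_2)$. The operator $R$ vanishes on $\mathcal F_{\le2}$, does not increase the number of legs, and satisfies*
$$\|R\xi\|\le\lambda^2\ell^C\|W_{12}\xi\|.\tag{2.5}$$

*Proof.* The anticommutation relations give $e^{\phi(\theta')}e^{\phi(\theta)}=e^{\phi(\theta+\theta')+c(\theta',\theta)}$ with a scalar bilinear form $c$. Consequently
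$$\omega\big(:\!e^{\phi(\theta')}\!:\,:\!e^{\phi(\theta)}\!:\big)=e^{\Phi(\theta+\theta')-\Phi(\theta)-\Phi(\theta')+c},\qquad e^{\phi(\theta')}:\!e^{\phi(\theta)}\!:\ =\ :\!e^{\phi(\theta+\theta')}\!:e^{\Phi(\theta+\theta')-\Phi(\theta)+c}.$$
Comparing coefficients yields two rules.

(i) The inner product of two Wick monomials is a signed sum of products of cumulants. The sum runs over partitions of the fields into blocks, each of which meets both monomials.

(ii) The product of an ordinary monomial $X$ and a Wick monomial, in either order, is a signed sum of terms of the following kind. Some fields are kept and form a Wick monomial. The others are partitioned into blocks, each containing a field of $X$, and replaced by cumulants. Only the cumulants of two-element blocks depend on the order.

By (i), $\langle I\xi,I\xi'\rangle=\langle\xi,G\xi'\rangle$, where $G$ is the normal-ordered exponential of a sum of vertices. There is a $1\to1$ vertex with kernel $\pm(n_\lambda-n)/w$. For each $m+j\ge4$ there is an $m\to j$ vertex given by $\kappa_{m+j}$ and the weights $w^{-1/2}$. A normal-ordered product of vertices is the second quantization of their tensor product. By (2.1) and (2.2), on $\mathcal F_{\le10\ell}$,
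$$\|G-1\|\le\exp\Big(C\lambda\ell+\sum_{4\le k\le20\ell}\ell^{Ck}\lambda^{k/2-1}\Big)-1\le\lambda\ell^C.$$
This proves (2.3), and extends $I$ from smooth kernels to $L^2$ kernels.

Next apply (ii) to the commutator of $\mathcal V$ with a Wick monomial. All terms cancel except those in which some two-element block joins $\mathcal V$ to the monomial. In such a term, call the $m$ absorbed fields of the monomial inputs, and the $j\le3$ kept fields of $\mathcal V$ outputs. If $j\ge1$, the term is an $m\to j$ vertex.

The commutator with $H_0$ gives $d\Gamma(\varsigma(p^2-\mu))$. It also gives terms without outputs, because $\Phi$ is not invariant under the free evolution. In $[H,:\!e^{\phi(\theta)}\!:]$, the terms without outputs add up to a scalar $F(\theta)$ times $:\!e^{\phi(\theta)}\!:$. All other terms have zero expectation. Thus $F(\theta)=\omega([H,:\!e^{\phi(\theta)}\!:])=0$ by invariance.

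The terms with only two-element blocks have $(m,j)=(1,3),(3,1),(2,2)$ or $(1,1)$. They give $B_+,B_-,D$ and the Hartree–Fock term in (1.2). For $D$ with inputs of opposite sign, the two orders contribute $\bar n_\lambda(p_1)n_\lambda(p_2)-n_\lambda(p_1)\bar n_\lambda(p_2)$, which is the stated factor up to sign.

The remaining terms form $R$. Each has an output, a two-element block containing an input, and a block of size at least four. The last block contains at most two fields of $\mathcal V$. Hence $m\ge3$ and $j\le2$. There are at most $4-j$ blocks, of total size $m+4-j$. By (2.1), the sum of the kernels with $m$ inputs is bounded in $C^2$ by $(Cm)^{Cm}\lambda^{\max\{2,(m-1)/2\}}$. Summing (2.2) over $m\le10\ell$ gives (2.5).

This proves $\mathbf LI=I\mathbb L$ for smooth kernels. The general case follows because $\mathbf L$ is closed. ∎

### 2.3 The trial vector

Extend $\Sigma$ to one leg by $\Sigma(p,+)=\Sigma(p)$ and $\Sigma(p,-)=\overline{\Sigma(p)}$. By Lemma B.1, it is smooth and compactly supported. The damped evolution
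$$U(t)=\exp\big(itL_0-\lambda^2t\,d\Gamma(\Sigma)\big),\qquad t\ge0,$$
is a contraction that acts on each leg separately.

**Definition 2.4 (Decay cascade).** For Theorem 1.2, let $r=1$ and $\psi_1(t)=U(t)\xi$, where $\xi\in\mathfrak k$ and $\|\xi\|\le1$. For Theorem 1.3, let $r=2$ and define $\psi_2(t)\in\mathcal F_2$ by
$$I\psi_2(t)=\zeta(f_{\lambda^2t}),\qquad f_s=e^{s(2p\cdot\nabla_x-\mathcal L)}f .$$
Let $N_*$ be the largest integer below $\sqrt\ell$ with the parity of $r$. For $N=r+2,r+4,\dots,N_*$, set
$$\psi_N(t)=i\lambda\int_0^tU(t-s)B_+\psi_{N-2}(s)\,ds.\tag{2.6}$$
The trial vector is $\Psi=\sum_N\psi_N$.

For $r=2$, the two legs of $\psi_2$ have opposite signs and total momentum $|q|\le C\lambda^2$. Moreover $\|\psi_2\|\le C$ and $\|\partial_t\psi_2\|\le C\lambda^2$. We let $\mathcal L$ act on $\psi_2$ through its action on $f_s$.

### 2.4 Key estimates

In the cascade, each leg splits into three at a rate of order $\lambda^2$. The new legs separate, so $B_-$ essentially acts only immediately after a splitting. This reproduces the damping already contained in $U$. Set
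$$\delta(t)=\lambda^{1/7}+\langle t\rangle^{-1/2},\qquad \langle t\rangle=(1+t^2)^{1/2}.$$
Let $S_N=d\Gamma(\Sigma)$ for $N\ne2$, and $S_2=\mathcal L$.

**Proposition 2.5 (Properties of the cascade).** *For $0\le t\le T$,*
$$\|\psi_N(t)\|\le\lambda^{-1/100},\qquad\|W_{12}\psi_N(t)\|\le\lambda^{99/100}\qquad(r+2\le N\le N_*),\tag{2.7}$$
$$\|B_-\psi_{N+2}(t)-i\lambda S_N\psi_N(t)\|\le\lambda^{99/100}\delta(t)\qquad(r\le N<N_*),\tag{2.8}$$
$$\|\psi_{N_*}(t)\|\le C_M\ell^{-M}\qquad\text{for every }M.\tag{2.9}$$

The truncation at $N_*$ leaves the error $\lambda B_+\psi_{N_*}$ in the equation. Integrating its norm over time would lose a factor $\lambda T\sim\lambda^{-1}$, which (2.9) cannot compensate. The next result reduces this loss to a power of $\ell$.

**Proposition 2.6 (Smoothing for the interacting dynamics).** *Let $\xi\in L^2([0,T];\mathcal F_{\le\ell})$ and $0\le t\le T$. Then*
$$\Big\|\int_0^te^{i(t-s)\mathbf L}IB_+\xi(s)\,ds\Big\|\le\ell^C\|\xi\|_{L^2},\qquad \Big\|\int_0^te^{i(t-s)\mathbf L}ID\xi(s)\,ds\Big\|\le\ell^C\|W_{12}\xi\|_{L^2}.$$

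## 3. Preliminary bounds

The estimates of this section remain valid after adding spectators.

**Lemma 3.1 (Separation of new legs).** *Let $b$ be a $1\to3$ vertex whose kernel is bounded in $C^{20}$. Let $i\neq i'$ be outputs, and let $k$ be a spectator. For $0\le u\le T$,*
$$\|W_{ii'}U(u)b\|+\|W_{ik}U(u)(b\otimes1)\|\le C\langle u\rangle^{-3/2},\tag{3.1}$$
$$\|W_{ik}U(u)(b\otimes1)\xi\|\le C\langle u\rangle^2\|W_{12}\xi\|\qquad(\xi\in\mathfrak k^{\otimes2}).\tag{3.2}$$
*For $0\le t\le t'\le T$,*
$$\Big\|\int_0^tU(t'-s)\,b\,\eta(s)\,ds\Big\|\le C\|\eta\|_{L^2}.\tag{3.3}$$
*The same bounds hold for $e^{iuL_0}$, including at $\lambda=0$, without restriction on the times.*

*Proof.* We prove (3.1) for any evolution that acts on each leg by $e^{iu\varsigma e(p)}c(p,\varsigma)$, with $c$ bounded in $C^{20}$. This class includes $U(u)$. It also includes $U(t_1)^*U(t_2)$, with $u=t_2-t_1$.

Expand the kernel of $b$ in a Fourier integral, and multiply by $\tilde\chi$ in each output. The coefficient is integrable. Up to translations of the outputs and choices of discrete indices, it therefore suffices to consider
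$$b_0f=\int dy\,f(y)\,g_y\otimes g_y\otimes g_y,\qquad g_y=g(\cdot-y),\quad \hat g=\tilde\chi .$$
If an operator $X$ acts on two outputs, the third contributes the integrable kernel $\langle g_y,g_{y'}\rangle$ to $\|Xb_0f\|^2$. Hence
$$\|Xb_0\|\le C\sup_y\|X(g_y\otimes g_y)\|.$$

The Hessian of $e$ is bounded below by $1$. Stationary phase shows that the evolved function $g^u$ satisfies $\|g^u\|_\infty\le C\langle u\rangle^{-3/2}$. Also $\|g^u\|_2\le C$. Since $\langle x\rangle^{-2}\in L^2(\mathbb R^3)$, we get
$$\sup_{y}\big\|\langle\cdot-y\rangle^{-2}g^u\big\|_2\le C\langle u\rangle^{-3/2}.$$
Apply this to leg $i$ at a fixed position of leg $i'$, or of leg $k$. The result is uniform in translations, and gives (3.1).

For (3.2), write $\xi=W_{12}^{-1}W_{12}\xi$ and commute the quadratic polynomial $W_{12}^{-1}$ to the left. Passing through $b$ replaces the position of the input by $x_i$, up to derivatives of the kernel. Each commutator with $U(u)$ costs at most $C\langle u\rangle$, since the momenta are bounded. The resulting polynomial in $x_i-x_k$ has degree at most two and is absorbed by $W_{ik}$.

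Finally, (2.2) for $b^*$ and (3.1) give
$$\|b^*U(t'-s)^*U(t'-s')b\|\le C\langle s-s'\rangle^{-3/2}.$$
Squaring the left side of (3.3) and using Young's inequality proves the claim. ∎

Two legs of opposite sign and small total momentum separate slowly. The occupation factor in $D$ compensates for this.

**Lemma 3.2 (Factorization of $D$).** *On two legs, $D=A_D^*QA_D$, where $\|Q\|\le C$ and*
$$\|A_D\xi\|\le C\|W_{12}\xi\|,\qquad\int_{\mathbb R}\|A_De^{iuL_0}\xi\|^2\,du\le C\|\xi\|^2.$$
*On pairs of opposite sign with total momentum $q$, we have $\|D\|\le C|q|$.*

*Proof.* Fix the discrete indices and the total momentum $q$. Denote the input momenta by $k,q-k$ and the output momenta by $k',q-k'$. By gauge invariance, $D$ preserves the sum of the signs. Let $h=1$ for equal signs and $h=|q|^{1/2}$ for opposite signs.

By Proposition 2.3 and the evenness of $n_\lambda$, the kernel of $D$ and its derivatives in $(k,k')$ up to order 19 are $O(h^2)$. This proves the last claim. It also shows that the Fourier transform of the kernel in $(k,k')$ is $O(h^2\langle y\rangle^{-8}\langle y'\rangle^{-8})$. The factorization therefore holds with
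$$(A_D\xi)(q,y)=\langle y\rangle^{-4}\,h\int dk\ \tilde\chi(k)\tilde\chi(q-k)\,e^{-ik\cdot y}\,\xi(k,q-k),$$
and with $Q$ uniformly Hilbert–Schmidt in $y$ at fixed $q$. Two integrations by parts give the bound in terms of $W_{12}$.

By the $TT^*$ argument at fixed $(q,y)$, the time integral is bounded once
$$\int_{\mathbb R}du\ h^2\Big|\int dk\ \tilde\chi(k)^2\tilde\chi(q-k)^2\,e^{iu(\varsigma_1e(k)+\varsigma_2e(q-k))}\Big|\le C.$$
For equal signs the phase is uniformly convex or concave, and the inner integral is $O(\langle u\rangle^{-3/2})$. For opposite signs its gradient has length at least $|q|$, and its higher derivatives are $O(|q|)$. The inner integral is then $O(\langle u|q|\rangle^{-2})$. Both cases give the required bound. ∎

## 4. The decay cascade

In this section, $C_N$ denotes constants bounded by $(CN)^{CN}$. Since $N_*\le\sqrt\ell$, they are all $\lambda^{-o(1)}$.

### 4.1 Close pairs

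**Lemma 4.1.** *For $r+2\le N\le N_*$ and $s,u\ge0$ with $s+u\le T$,*
$$\|\psi_N(s)\|\le C_N,\qquad\|W_{12}U(u)\psi_N(s)\|\le C_N\lambda\langle u\rangle^{-1/3}.\tag{4.1}$$

*Proof.* By (3.3), $\sup\|\psi_N\|\le N^C\lambda T^{1/2}\sup\|\psi_{N-2}\|$. This proves the first bound.

We prove the second by induction, starting from
$$U(u)\psi_N(s)=i\lambda\int_0^sU(u+s-s')B_+\psi_{N-2}(s')\,ds'.$$
Expand the antisymmetrization according to which three legs are outputs of $B_+$. There are at most $N^3$ choices.

If leg 1 or leg 2 is an output, (3.1) bounds the contribution by
$$C_{N-2}\,\lambda\int_u^\infty\langle u'\rangle^{-3/2}du'\le CC_{N-2}\,\lambda\langle u\rangle^{-1/2}.$$

Otherwise both are spectators. Then $N-2\ge3$, so $N-2\ge r+2$ and the induction hypothesis applies. The operator $W_{12}$ commutes with the vertex, and we use (3.3). On the leg that splits, $U$ has an inverse bounded by $e^{C\tau}$. The contribution is thus at most
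$$C\lambda\Big(\int_0^s\|W_{12}U(u+s-s')\psi_{N-2}(s')\|^2ds'\Big)^{1/2}\le CC_{N-2}\,\lambda^2T^{1/6}.$$
Since $\lambda^2T^{1/6}\le C\lambda\langle u\rangle^{-1/3}$ for $u\le T$, the induction closes. ∎

This proves (2.7).

### 4.2 Recombination

Let $Y$ be one of the $3\to1$ vertices $B_-$ and $B_+^*$. On $\mathcal F_1$, define
$$S_Y(u)=YU(u)B_+U(u)^{-1}.$$
Let $S_Y^0(u)$ be the same expression at $\lambda=0$, and put $\Sigma_Y=\int_0^\infty S_Y^0(u)\,du$. By (2.2), (3.1) and Proposition 2.3,
$$\|S_Y(u)\|+\|S_Y^0(u)\|\le C\langle u\rangle^{-3/2},\qquad\|S_Y(u)-S_Y^0(u)\|\le C\lambda\langle u\rangle.\tag{4.2}$$
Lemma B.1 shows that
$$\Sigma_{B_-}=\Sigma,\qquad\operatorname{Re}\Sigma_{B_+^*}=\gamma.\tag{4.3}$$

**Lemma 4.2.** *For $r\le N<N_*$ with $N\ne2$, and $0\le t\le T$,*
$$\|Y\psi_{N+2}(t)-i\lambda\,d\Gamma(\Sigma_Y)\psi_N(t)\|\le C_N\lambda\,\delta(t).\tag{4.4}$$
*For $r=2$, we have $\|B_-\psi_4(t)-i\lambda\mathcal L\psi_2(t)\|\le C\lambda\,\delta(t)$.*

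*Proof.* We have
$$Y\psi_{N+2}(t)=i\lambda\int_0^tYU(u)B_+\psi_N(t-u)\,du.$$
Sort the terms by the number of outputs of $B_+$ that $Y$ absorbs. The combinatorial factors are at most $(N+2)^C$. First let $N\neq2$. For $N=1$, only the third case below occurs.

*No output is absorbed.* Then $Y$ acts on three spectators. By (3.3), (2.2) and (4.1), the contribution is at most
$$N^C\lambda\Big(\int_0^t\|W_{12}U(u)\psi_N(t-u)\|^2du\Big)^{1/2}\le C_N\lambda^{5/3}.$$

*One or two outputs are absorbed.* Then $Y$ absorbs an output $i$ and a spectator $k$. By (2.2) we may insert $W_{ik}$. We then use either (3.1), or (3.2) together with (4.1). The contribution is at most
$$C_N\lambda\int_0^\infty\min\{\langle u\rangle^{-3/2},\lambda\langle u\rangle^2\}\,du\le C_N\lambda^{1+1/7}.$$

*All three outputs are absorbed.* These terms add up to
$$i\lambda\int_0^td\Gamma(S_Y(u))\,U(u)\psi_N(t-u)\,du.$$
By (2.6), $\|U(u)\psi_N(t-u)-\psi_N(t)\|\le C_N\lambda u$; for $N=1$ the difference vanishes. By (4.2), the expression differs from $i\lambda\,d\Gamma(\Sigma_Y)\psi_N(t)$ by at most
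$$C_N\lambda\Big(\int_0^\infty\min\{\langle u\rangle^{-3/2},\lambda\langle u\rangle\}\,du+\int_t^\infty\langle u\rangle^{-3/2}du\Big)\le C_N\lambda\,\delta(t).\tag{4.5}$$
This proves (4.4).

Now let $N=r=2$, and put $Z(u)=B_-U(u)B_+$ on $\mathcal F_2$. There is only one spectator, so $B_-$ absorbs at least two outputs. Hence $\|Z(u)\|\le C\langle u\rangle^{-3/2}$ by (3.1).

The operator $Z(u)$ preserves the total momentum $q$. In each fibre, use as coordinate the coefficient of $:\!a^*_{p+q/2,\sigma}a_{p-q/2,\sigma}\!:$. The terms with three absorbed outputs are multiplication operators in $p$. Those with two are integral operators on a bounded set. Each multiplier or kernel is an integral, over a bounded set, of vertex kernels times one-leg propagators.

Since $|q|\le C\lambda^2$, setting $q=0$ and $\lambda=0$ changes these multipliers and kernels by at most $C\lambda\langle u\rangle$. Call the resulting operator $Z^0(u)$. Lemma B.1 gives $\int_0^\infty Z^0(u)\,du=\mathcal L$. As $\|\psi_2(t-u)-\psi_2(t)\|\le C\lambda^2u$, the error is again bounded as in (4.5). ∎

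Together with (4.3), this proves (2.8).

### 4.3 The number of legs

Let $J_N=2\langle\psi_N,d\Gamma(\gamma)\psi_N\rangle$, so that $0\le J_N\le CN\|\psi_N\|^2$. By (2.6),
$$\partial_t\|\psi_N\|^2=-\lambda^2J_N+2\operatorname{Re}\big(i\lambda\langle B_+^*\psi_N,\psi_{N-2}\rangle\big).$$
For $N=r+2$, the last term is $O(\lambda^2)$ by (2.2) and (4.1). For $N\ge r+4$, (4.4) and (4.3) give
$$\partial_t\|\psi_N\|^2=\lambda^2(J_{N-2}-J_N)+O\big(C_N\lambda^2\delta(t)\big).$$
Thus the gain of one sector equals the loss of the previous one, up to a small error.

Consider $\mathcal M=\sum_{N\ge r+2}N^{4M}\|\psi_N\|^2$. Summation by parts and $(N+2)^{4M}-N^{4M}\le C_MN^{4M-1}$ yield
$$\partial_t\mathcal M\le C_M\lambda^2(1+\mathcal M)+C_M\lambda^{2-1/100}\delta(t).$$
We have $\mathcal M(0)=0$ and $\lambda^2\int_0^T\delta(t)\,dt\le C\lambda^{1/7}$. Grönwall's lemma gives $\mathcal M\le C_M$ on $[0,T]$. Since $N_*\ge\sqrt\ell/2$, we obtain (2.9). This completes the proof of Proposition 2.5. ∎

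## 5. Smoothing for the interacting dynamics

We now prove Proposition 2.6. The idea is to solve the inhomogeneous equation perturbatively on intervals slightly shorter than the kinetic time. The intervals are then joined using unitarity.

### 5.1 Free estimates

On $\mathcal F_{\le10\ell}$, let $A=B_-\oplus B_+^*\oplus A_D$, where $A_D$ acts on the first two legs. The dual of (3.3) and Lemma 3.2 give
$$\|A\|\le\ell^C,\qquad\int_{\mathbb R}\|Ae^{itL_0}\xi\|^2dt\le\ell^C\|\xi\|^2.\tag{5.1}$$
On $\mathcal F_{\le10\ell-2}$ we can write
$$B_-=P_1A,\qquad B_+=A^*P_2,\qquad D=A^*P_3A,\tag{5.2}$$
with $\|P_i\|\le\ell^C$ and $\|P_3A\xi\|\le\ell^C\|W_{12}\xi\|$. It therefore suffices to prove
$$\Big\|\int_0^te^{i(t-s)\mathbf L}IA^*\eta(s)\,ds\Big\|\le\ell^C\|\eta\|_{L^2}\tag{5.3}$$
whenever $A^*\eta(s)\in\mathcal F_{\le\ell+2}$.

For an interval $J=[t_0,t_1]\subset[0,T]$, define
$$(\mathcal GF)(t)=\int_{t_0}^te^{i(t-s)L_0}F(s)\,ds,\qquad|||\xi|||=\sup_J\|\xi\|+\|A\xi\|_{L^2(J)}.$$
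We claim that
$$|||\mathcal GF|||\le\ell^C\|F\|_{L^1(J)},\qquad|||\mathcal GA^*\eta|||\le\ell^C\|\eta\|_{L^2(J)}.\tag{5.4}$$
The first bound follows from (5.1) and Minkowski's inequality. The bound on $\sup\|\mathcal GA^*\eta\|$ is the dual of (5.1).

To estimate $A\mathcal GA^*$, we decompose the triangle $\{s<t\}$ dyadically, as in [CK]. At each level, pair the left half of every dyadic subinterval of $J$ with its right half. On each resulting square the time ordering is automatic, so (5.1) and its dual bound the operator by $\ell^C$. Squares of the same level have disjoint rows and columns. After $O(\log T)=O(\ell)$ levels, only triangles of side at most one remain. They contribute at most $\|A\|^2$. This proves (5.4).

### 5.2 A short interval

Let $|J|\le\lambda^{-2}\ell^{-C_1}$, and define
$$\xi_0=\mathcal GA^*\eta,\qquad\xi_{k+1}=i\lambda\,\mathcal G(B_++B_-+D)\xi_k.$$
By (5.2), the three sources satisfy
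$$\|B_-\xi_k\|_{L^1}\le\ell^C|J|^{1/2}|||\xi_k|||,\qquad\|P_2\xi_k\|_{L^2}\le\ell^C|J|^{1/2}|||\xi_k|||,\qquad\|P_3A\xi_k\|_{L^2}\le\ell^C|||\xi_k|||.$$
For $k\le k_*:=\lceil\ell\rceil$, the vectors $\xi_k$ lie in $\mathcal F_{\le4\ell}$. If $C_1$ is large, (5.4) gives
$$|||\xi_{k+1}|||\le\ell^C\big(\lambda|J|^{1/2}+\lambda\big)|||\xi_k|||\le e^{-2}|||\xi_k|||.$$
In particular, $|||\xi_{k_*}|||\le\lambda^2|||\xi_0|||$.

The sum $\xi=\sum_{k\le k_*}\xi_k$ vanishes at $t_0$ and solves
$$\partial_t\xi-i\mathbb L\xi=A^*\eta-iR\xi-i\lambda(B_++B_-+D)\xi_{k_*}.$$
By (2.5), the last two terms have $L^1(J)$ norm at most $|J|\lambda^2\ell^C|||\xi_0|||\le\ell^C\|\eta\|_{L^2(J)}$. Apply $I$, and use Proposition 2.3 and Duhamel's formula in $\mathcal H$. This gives
$$\Big\|\int_Je^{i(t_1-s)\mathbf L}IA^*\eta(s)\,ds\Big\|\le\|I\xi(t_1)\|+\ell^C\|\eta\|_{L^2(J)}\le\ell^C\|\eta\|_{L^2(J)}.$$

### 5.3 Conclusion of Proposition 2.6

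Divide $[0,t]$ into at most $\tau\ell^{C_1}+1$ such intervals. The contribution of each is propagated to time $t$ by the unitary $e^{i(t-t_1)\mathbf L}$. The triangle inequality gives (5.3). ∎

## 6. Conclusion of Theorems 1.2 and 1.3

For $r=2$, we have $e(p+q/2)-e(p-q/2)=2p\cdot q+O(\lambda|q|)$ and $|q|\le C\lambda^2$. With the last assertion of Lemma 3.2, this shows
$$\partial_t\psi_2=i(L_0+\lambda D)\psi_2-\lambda^2\mathcal L\psi_2+O(\lambda^3).$$
Let $\Psi'=\Psi-\psi_r$. In both cases $r=1,2$, Definition 2.4 and (2.4) give
$$\partial_t\Psi-i\mathbb L\Psi=\mathcal R-i\lambda B_+\psi_{N_*}-i\lambda D\Psi',$$
$$\mathcal R=-\sum_{N<N_*}\big(\lambda^2S_N\psi_N+i\lambda B_-\psi_{N+2}\big)-\lambda^2d\Gamma(\Sigma)\psi_{N_*}-iR\Psi'+O(\lambda^3).$$
By Proposition 2.5 and (2.5),
$$\int_0^T\|\mathcal R\|\,dt\le C\lambda^{1/8}+C_M\ell^{1-M}.$$
By Proposition 2.6, the other two terms contribute to Duhamel's formula at most
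$$\ell^C\lambda T^{1/2}\big(\sup\|\psi_{N_*}\|+\sup\|W_{12}\Psi'\|\big)\le C_M\ell^{C-M}.$$
The exponent $C$ does not depend on $M$. After renaming $M$, we obtain
$$\sup_{0\le t\le T}\big\|e^{it\mathbf L}I\psi_r(0)-I\Psi(t)\big\|\le C_M\ell^{-M}.$$
Take the inner product with $I\xi'$, where $\xi'\in\mathcal F_r$, and use (2.3) and (2.7). The result is
$$\big|\langle I\xi',e^{it\mathbf L}I\psi_r(0)\rangle-\langle\xi',\psi_r(t)\rangle\big|\le C_M\ell^{-M}\|\xi'\|.\tag{6.1}$$

For $r=1$, the bound is uniform in $\|\xi\|\le1$. Let $f,g$ have momentum support in $K$. Taking legs of sign $+$ gives
$$\omega\big(a(g)\,\alpha_t(a^*(f))\big)=\int d1\ \bar n_1\,\overline{g(1)}f(1)\,e^{ite(p_1)-\lambda^2t\Sigma(p_1)}+O\big(\ell^{-M}\|f\|\|g\|\big).$$
Taking legs of sign $-$ and conjugating gives the same formula for $\omega(\alpha_t(a^*(f))\,a(g))$, with $n$ in place of $\bar n$. We add the two formulas. Since the norm of a multiplication operator is the essential supremum of its multiplier, Theorem 1.2 follows.

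For $r=2$, choose $I\xi'=\zeta(g)$. With $s=\lambda^2t$,
$$\langle\xi',\psi_2(t)\rangle=\sum_\sigma\int\frac{dk\,dp}{(2\pi)^6}\ \overline{\hat g}\,\hat f_s\ \bar n(p+\lambda^2k/2)\,n(p-\lambda^2k/2)=\langle g,f_s\rangle_{\rm eq}+O(\lambda^2).$$
Thus (6.1) proves Theorem 1.3. ∎

## Appendix A. Bounds on the Gibbs state

We prove Proposition 2.1. Write $\mathcal V=\int dx\,\mathcal V_x$ as in (1.1). Each $\mathcal V_x$ is bounded. For a box $\Lambda$, let $\alpha_t^\Lambda$ be the dynamics of $H_0+\lambda\int_\Lambda\mathcal V_x\,dx$. Let $\omega_\Lambda$ be its Gibbs state, obtained from the free Fermi state by this bounded perturbation [BR, Section 5.4]. We define $\alpha_t$ and $\omega$ as the limits $\Lambda\uparrow\mathbb R^3$.

**Dynamics** (compare [GNRS]). Consider the Dyson series for $\alpha_t^\Lambda(a(f))$, with $f$ smooth and of compact momentum support. For $|t|\le1$, the anticommutator of $c_{x,\sigma}$ with a freely evolved field is uniformly integrable in $x$. The $k$-fold commutator has at most $\prod_{i\le k}4(2i-1)$ terms, each bounded by $C^k$ after the spatial integrations. Time ordering supplies the factor $|t|^k/k!$.

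The series therefore converges for small $|t|$, uniformly in $\Lambda$. Dominated convergence gives a norm limit on the generators of the algebra, and hence on every observable. The group property extends the limit to all $t$. On polynomials with integrable kernels and compact momentum support, the generator is $i[H,\cdot\,]$.

**Cumulants.** Consider $m$ external fields at positions $y_1,\dots,y_m$, each smeared by a smooth momentum cut-off. The term of order $k$ in their cumulant is $(-\lambda)^k/k!$ times a free, imaginary-time ordered, truncated expectation. It involves these fields and $k$ copies of $\mathcal V_x$, each integrated over $\Lambda\times[0,\beta]$. We use two known results.

1. *The tree formula* [Le, GM]. A free truncated expectation of several monomials is a signed sum over sets of contractions that form a spanning tree on the monomials. Each term is the product of these contractions times a probability average of a determinant. The entries of the determinant are the covariances of the remaining fields, multiplied by inner products of unit vectors attached to the monomials.

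2. *The determinant bound* [PS, Theorem 2.4]. For the time-ordered covariance with integrable momentum cut-off $\chi^2$, such a determinant of size $d$ is bounded by $C^d$. The bound is uniform in the positions, times and unit vectors.

Let $m\ge4$, or $m=2$ and $k\ge1$. Each external field is a leaf of the tree and is contracted with a field $c$ or $c^*$. This gives the support property. The determinant contains the remaining $2k+2-m$ fields, so $k\ge m/2-1$.

There are at most $C^{m+k}(m+k)!$ trees. Each contraction is a Schwartz function of the spatial separation, uniformly in imaginary time. Distribute the weight $(1+\operatorname{diam}\{y_i\})^{20}$ multiplicatively over the lines of the tree and the potentials $V$. The weighted $L^1$ norm of the cumulant, with $y_1$ fixed, is then at most
$$\sum_{k\ge\max\{1,\,m/2-1\}}\frac{(m+k)!}{k!}\,C^{m+k}\lambda^k\le m!\,C^m\lambda^{\max\{1,\,m/2-1\}}.$$
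For $m=2$ the free term has been omitted.

The bound is uniform in $\Lambda$, so the cumulants converge term by term and define a state $\omega$. Fourier transformation gives (2.1). The symmetries can be read off from the limiting series. Invariance under $\alpha_t$ follows from $\omega_\Lambda\circ\alpha_t^\Lambda=\omega_\Lambda$ and the norm convergence of the dynamics. For the corresponding lattice estimates, see [Sa]. ∎

## Appendix B. Evaluation of the collision terms

In this appendix $\lambda=0$.

**Lemma B.1.** *The function $\Sigma$ belongs to $C_c^\infty$, and $\gamma\ge0$. The identities (4.3) hold. The operator $\mathcal L$ is bounded and nonnegative, and $\int_0^\infty Z^0(u)\,du=\mathcal L$.*

*Proof.* Put $p_3=p_1+k$ and $p_4=p_1+k'$. Then $\Omega=-2k\cdot k'$ does not depend on $p_1$. By stationary phase, the inner integral in (1.3) is $O(\langle u\rangle^{-3})$, together with all its derivatives in $p_1$. Thus $\Sigma\in C_c^\infty$, and
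$$\gamma(p_1)=\frac\pi2\int d2\,d3\,d4\ \delta_P\,\delta(\Omega)\,|v|^2\big(n_2\bar n_3\bar n_4+\bar n_2n_3n_4\big)\ge0 .$$

*One leg.* We identify vectors with Wick polynomials. Rule (ii) in the proof of Proposition 2.3 gives
$$B_+a_1^*=\frac12\int d2\,d3\,d4\ \delta_P\,v(12;34):\!a_3^*a_4^*a_2\!:,$$
$$B_-:\!a_3^*a_4^*a_2\!:\ =\big(n_2\bar n_3\bar n_4+\bar n_2n_3n_4\big)\int d1\ \delta_P\,v(12;34)\,a_1^*.$$
The free evolution between the two vertices contributes $e^{iu\Omega}$. Hence $\Sigma_{B_-}=\Sigma$ on legs of sign $+$. Taking adjoints of the fields gives $\overline\Sigma$ on legs of sign $-$.

For $Y=B_+^*$, the inner product of the free state produces (1.3) with a different occupation factor. It is $n_2\bar n_3\bar n_4/\bar n_1$ for sign $+$. For sign $-$ it is $\bar n_2n_3n_4/n_1$, and the phase is conjugated. The real part of the time integral restricts to $\Omega=0$, where
$$n_1n_2\bar n_3\bar n_4=\bar n_1\bar n_2n_3n_4.\tag{B.1}$$
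By (B.1), both factors equal $n_2\bar n_3\bar n_4+\bar n_2n_3n_4$ there. This proves (4.3).

*Two legs.* Write $\Delta f=f_3+f_4-f_1-f_2$, and omit the variable $x$. Symmetrizing (1.4) with (B.1) gives
$$\langle g,\mathcal Lf\rangle_{\rm eq}=\frac\pi4\int d1\,d2\,d3\,d4\ \delta_P\,\delta(\Omega)\,|v|^2\,n_1n_2\bar n_3\bar n_4\ \overline{\Delta g}\,\Delta f.\tag{B.2}$$
Thus $0\le\mathcal L\le C\|\gamma\|_\infty$.

In the fibre $q=0$, the function $f$ represents $\int d1\,f_1a_1^*a_1$. The identities below are identities between kernels, and expectations are per unit volume. Applying $e^{iuL_0}B_+$ gives
$$X_u=\frac14\int d1\,d2\,d3\,d4\ \delta_P\,v(12;34)\,\Delta f\,e^{-iu\Omega}\,a_1^*a_2^*a_4a_3 .$$

Let $\omega_F$ be the translation-invariant quasi-free state with occupation numbers $F(p,\sigma)$. Every self-contraction of $X_u$ in $\omega_F$ forces $\Delta f=0$. So $X_u$ is Wick ordered for every $F$, and Wick's theorem gives
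$$\omega_F([\mathcal V,X_u])=\frac14\int d1\,d2\,d3\,d4\ \delta_P\,|v|^2\,\Delta f\,\cos(u\Omega)\,\big(\bar F_1\bar F_2F_3F_4-F_1F_2\bar F_3\bar F_4\big).\tag{B.3}$$
The sine term cancels under the exchange $(12)\leftrightarrow(34)$.

By definition, $Z^0(u)f=B_-X_u$ is the quadratic part of the Wick expansion of $[\mathcal V,X_u]$ in the state $\omega_n$. Therefore, for real $g$, the quantity $\langle g,Z^0(u)f\rangle_{\rm eq}$ is the derivative of (B.3) at $F=n$ in the direction $n\bar ng$. Integration over $u>0$ replaces $\cos(u\Omega)$ by $\pi\delta(\Omega)$. On $\Omega=0$, the derivative of the last bracket in (B.3) is $n_1n_2\bar n_3\bar n_4\,\Delta g$, by (B.1). The result is (B.2). ∎
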